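# The sample complexity of quantum homodyne tomography

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to logarithmic factors, how many homodyne measurements are needed to learn the state of one mode of light to accuracy ε in trace norm. For states of rank $r\ge2$ on $d$ Fock levels the answer is $\min\{(dr)^{3/2}\varepsilon^{-2},\,dr^2\varepsilon^{-4}\}$. For arbitrary states with mean photon number at most $E$ it is $E^3\varepsilon^{-5}$. For pure states of bounded energy it is $\varepsilon^{-4}$, which no quantum measurement can improve. For inefficient detectors we find the sharp exponent of the minimax risk over the classes of Naulet and Barat. The rate is the square of the one they conjectured to be optimal.

## 1. Introduction

Let $h_0,h_1,\dots$ be the Hermite (Fock) basis of $L^2(\mathbb R)$. Let $Nh_k=kh_k$, and let $P_d$ project onto the span of $h_0,\dots,h_{d-1}$. A state is a positive operator of trace one. The quadratures are $X_\theta=e^{i\theta N}X_0e^{-i\theta N}$, where $X_0$ is multiplication by $x$.

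For a vector $u$ put $p_u(x,\theta)=|(e^{-i\theta N}u)(x)|^2$, and extend $uu^*\mapsto p_u$ linearly to a map $A\mapsto p_A$ on trace-class operators. A *homodyne sample* from $\rho$ consists of a uniform phase $\theta\in[0,2\pi)$ and a real number with density $p_\rho(\cdot,\theta)$.

A detector of efficiency $\eta<1$ adds independent Gaussian noise with characteristic function $e^{-\gamma t^2}$, where $\gamma=(1-\eta)/(4\eta)$. Detectors are ideal unless stated otherwise.

For a class $\mathcal S$ of states and $n$ independent samples, define
$$\mathcal R_n(\mathcal S)=\inf_{\hat\rho}\sup_{\rho\in\mathcal S}\mathbb E\|\hat\rho-\rho\|_1,\qquad n^*(\mathcal S,\varepsilon)=\min\{n:\mathcal R_n(\mathcal S)\le\varepsilon\}.$$
Requiring $\hat\rho$ to be a state changes the risk by at most a factor 2.

### Previous work

Artiles, Gill and Guţă [2] proved consistency of density matrix estimators and asked for rates. Minimax results are known for very smooth Wigner functions, in pointwise, uniform and $L^2$ loss [5, 11, 14]. Hilbert–Schmidt upper bounds are known for rapidly decaying density matrices [1, 3]. Naulet and Barat [18] proved a posterior contraction rate for pure states. They conjectured that it is optimal and left the lower bound open.

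The trace norm controls the predictions for all subsequent measurements. In this norm the known bounds are as follows.

- On $d$ Fock levels, Gandhari et al. [10] obtain $O(d^{13/3}\varepsilon^{-2}\log d)$ samples and leave lower bounds open. The pattern function estimate of [2] on which they rely gives $O(d^{10/3}\varepsilon^{-2})$ if used through the Hilbert–Schmidt norm. See [20] for discretized measurements, and [4] for upper bounds under moment constraints.
- With freely chosen single-copy measurements, $O(dr^2\varepsilon^{-2})$ copies suffice for rank $r$ [12]. For $r=d$ this is optimal even with adaptivity [7].
- For energy-constrained states and general measurements, bounds are given in [16], and the optimal sample complexity is listed as open in [17]. For pure states of one mode, Butucea, Guţă and Nussbaum [6] found the optimal rate over all measurements, which is $n^{-1/4}$ under an energy constraint. They proposed their rates as a benchmark for homodyne tomography.

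To our knowledge, matching bounds for homodyne data were not known for any of these classes.

### Results

Write $L=\log(2d)$. Let $\mathcal S(d,r)$ be the set of states $\rho=P_d\rho P_d$ of rank at most $r$.

**Theorem 1.** *There are absolute constants $c,C,d_0,\varepsilon_0>0$ such that, for $d\ge d_0$, $2\le r\le d$ and $\varepsilon\le\varepsilon_0$,*
$$\frac cL\min\Big\{\frac{(dr)^{3/2}}{\varepsilon^2},\frac{dr^2}{\varepsilon^4}\Big\}\le n^*(\mathcal S(d,r),\varepsilon)\le CL^6\min\Big\{\frac{(dr)^{3/2}}{\varepsilon^2},\frac{dr^2}{\varepsilon^4}\Big\}.$$
*The upper bound also holds for $r=1$. For $r=d$ it improves to $Cd^3/\varepsilon^2$.*

Thus homodyne detection matches the best adaptive single-copy measurement on general states. At constant accuracy it also matches the bound $dr^2$ for every rank, up to logarithms. At higher accuracy it loses a factor $\min\{\sqrt{d/r},\varepsilon^{-2}\}$, with a transition at $\varepsilon=(r/d)^{1/4}$.

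**Theorem 2.** *Fix $\kappa>0$. Let $E\ge1$ and $\varepsilon\le\varepsilon_0(\kappa)$. Up to constants depending on $\kappa$ and powers of $\log(E/\varepsilon)$, the class $\{\rho:\operatorname{tr}\rho N^\kappa\le E^\kappa\}$ has*
$$n^*=E^3\,\varepsilon^{-2-3/\kappa}.$$

An energy constraint ($\kappa=1$) therefore gives the rate $n^{-1/5}$. For pure states, homodyne data reach the benchmark of [6].

**Theorem 3.** *Let $\mathcal P(E)$ be the set of pure states with $\operatorname{tr}\rho N\le E$, where $E\ge1$. For $n\ge2$,*
$$c\,n^{-1/4}\le\mathcal R_n(\mathcal P(E))\le C_E\,n^{-1/4}(\log n)^C .$$
*The lower bound holds for every joint measurement on $n$ copies.*

The new part of Theorem 3 is the upper bound.

For the last result, let $\varphi_z$, $z\in\mathbb R^2$, be the coherent states. Let $\mathcal C(\beta,\alpha,M)$ be the set of pure states $\psi\psi^*$ with $\int|\langle\varphi_z,\psi\rangle|e^{\beta|z|^\alpha}dz\le M$.

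**Theorem 4.** *Let $\gamma,\beta>0$, $0<\alpha<1$ and $M\ge M_0(\beta,\alpha)$. For noisy data,*
$$\mathcal R_n(\mathcal C(\beta,\alpha,M))=\exp\Big\{-(\beta+o(1))\Big(\frac{\log n}{2\gamma}\Big)^{\alpha/2}\Big\}.$$

These are the classes of [18], after a change of units that preserves $\beta\gamma^{-\alpha/2}$. The rate conjectured there to be optimal has $\beta/2$ in place of $\beta$.

We do not determine the optimal logarithms, the dependence on $E$ in Theorem 3, or the sharp joint dependence on $d$ and $\varepsilon$ when $r=1$ in Theorem 1.

### Notation and standard tools

We write $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$ for the operator, Hilbert–Schmidt and trace norms. The $j$th largest eigenvalue is $\lambda_j$. Constants $c,C$ may change from line to line.

**(T1)** [19, Theorems 6.1.1 and 4.1.1.] Let $Z_i$ be independent centered Hermitian $d\times d$ matrices with $\|Z_i\|\le b$, and let $\nu=\|\sum\mathbb EZ_i^2\|$. Then $\mathbb E\|\sum Z_i\|\le\sqrt{2\nu L}+bL/3$. The last term can be dropped if the $Z_i$ are fixed matrices multiplied by random signs.

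**(T2)** [19, Corollary 3.4.2.] For Hermitian matrices, $H_0$ fixed and $H$ random, $\mathbb E\operatorname{tr}e^{H_0+H}\le\operatorname{tr}\exp(H_0+\log\mathbb Ee^H)$.

**(T3)** (Fano.) Suppose that every ball of radius $t$ has prior mass at most $e^{-h}$. Then an estimator lies within $t$ of the parameter with probability at most $(I+\log2)/h$, where $I$ is the mutual information. For independent observations, $I$ is at most the sum of their prior-averaged $\chi^2$-divergences from any fixed reference laws.

## 2. A block variance bound

Let $\chi_A(t,\theta)=\operatorname{tr}(Ae^{itX_\theta})=\int e^{itx}p_A(x,\theta)\,dx$. The quantum Plancherel formula, in polar coordinates, is
$$\operatorname{tr}(A^*B)=\tfrac12\,\mathbb E_\theta\int|t|\,\overline{\chi_A}\,\chi_B\,dt.\tag{1}$$

Let $\mathbf a$ be the annihilation operator. Normal ordering gives $e^{2\lambda X_0}=e^{\lambda^2}e^{\sqrt2\lambda\mathbf a^*}e^{\sqrt2\lambda\mathbf a}$, so $\|e^{\lambda X_\theta}P_d\|\le e^{\lambda^2/2+|\lambda|\sqrt{2d}}$. Optimizing over $\lambda$ yields
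$$\|\mathbf 1_{|X_\theta|>y}P_d\|^2\le2e^{-(y-\sqrt{2d})_+^2},\qquad\|P_de^{itX_\theta}P_d\|\le e^{-(|t|-2\sqrt{2d})_+^2/4}.\tag{2}$$
For the second bound, conjugate $e^{itX_\theta}$ by $e^{\lambda X_{\theta+\pi/2}}$, which multiplies it by $e^{\pm\lambda t}$.

From $\|u\|_\infty^2\le\|u\|\|u'\|$ and $\|u'\|^2\le\langle u,(2N+1)u\rangle$ we also get
$$p_\rho\le\sqrt{2\operatorname{tr}\rho N+1},\qquad p_{P_d}=\sum_{k<d}h_k^2\le\sqrt{2d}.\tag{3}$$

Put $m_A(\theta)=\sup_x|p_A(x,\theta)|$ and $T=4\sqrt d$. The next lemma is an operator analogue of the planar Kakeya maximal bound [8], proved by the usual Fourier argument. It is also a logarithmic endpoint version of the Strichartz inequality in [9].

**Lemma 1.** *If $A=P_dAP_d$, then $\mathbb E_\theta\,m_A^2\le CL\|A\|_2^2$.*

*Proof.* Fourier inversion gives $m_A\le\int|\chi_A|\,dt$. We have $|\chi_A|\le\sqrt d\,\|A\|_2\|P_de^{itX_\theta}P_d\|$. By (2), the ranges $|t|\le d^{-1/2}$ and $|t|\ge T$ contribute at most $C\|A\|_2$.

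By Cauchy–Schwarz, the square of the remaining integral is at most $2\log(4d)\int|t||\chi_A|^2dt$. Average over $\theta$ and use (1). ∎

The matrix of *pattern functions* is
$$F(x,\theta)=\tfrac12\int|t|\,e^{itx}P_de^{-itX_\theta}P_d\,dt .$$
It is Hermitian, and $\|F\|\le Cd$ by (2). By (1), its mean under any state $\rho$ is $P_d\rho P_d$. We write $\bar F$ for its sample average.

**Lemma 2.** *For projections $A,B\le P_d$ of ranks $a,b$,*
$$\mathbb E_\theta\sup_x\|AF(x,\theta)B\|_2^2\le CL\,d\sqrt{ab}.$$
*Moreover, $\|F\|_2\le Cd$.*

*Proof.* Fix a smooth even function $\omega$ of compact support, equal to 1 on $[-1,1]$. Let $K(y)=\frac12\int|t|\omega(t/T)e^{ity}dt$. Scaling and two integrations by parts give $|K(y)|\le CT^2/(1+T^2y^2)$, so $\int|K|\le CT$.

Write $K_x=K(x-X_\theta)$. By (2), $\|F-P_dK_xP_d\|_2\le C$. Also
$$\|A|K_x|^{1/2}\|_2^2=\int|K(x-y)|\,p_A(y,\theta)\,dy\le CTm_A(\theta).$$
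Hence
$$\|AK_xB\|_2^2\le\|A|K_x|^{1/2}\|_2^2\,\||K_x|^{1/2}B\|_2^2\le Cd\,m_Am_B.$$
The first claim follows from Cauchy–Schwarz and Lemma 1. The second follows from (3), with $A=B=P_d$. ∎

## 3. Elimination by operator confidence bounds

The variance of $F$ can be large in some directions. Lemma 2 shows, however, that its compression to *any* subspace has small variance in most directions of that subspace. We exploit this by repeatedly discarding half of the space.

The first ingredient is an empirical Bernstein bound of a standard type; compare [13].

**Lemma 3.** *Let $G_1,\dots,G_m$ be independent copies of a Hermitian $a\times a$ matrix $G$. Let $\lambda>0$ satisfy $\lambda\|G\|\le\frac12$. There is a random variable $\xi\ge0$ with $\mathbb E\xi\le\log(2a)$ such that*
$$\mathbb EG\preceq\frac1m\sum_i(G_i+\lambda G_i^2)+\frac{\xi}{\lambda m}I.$$

*Proof.* Put $H_i=-\lambda G_i-\lambda^2G_i^2$. We have $e^{-y-y^2}\le1-y$ for $|y|\le\frac12$. Since the logarithm is operator monotone, $\log\mathbb Ee^{H_i}\preceq-\lambda\mathbb EG$.

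Applying (T2) $m$ times gives $\mathbb E\operatorname{tr}\exp(m\lambda\mathbb EG+\sum H_i)\le a$. Let $\xi$ be the positive part of the largest eigenvalue of this exponent. Then $\mathbb Ee^\xi\le a+1$, and Jensen's inequality finishes the proof. ∎

**Lemma 4.** *Let $G$ be a random Hermitian $d\times d$ matrix with mean $Y$, and let $k,m\ge1$ be integers. Suppose that $\|G\|\le\frac12\sqrt{m\nu}$ and*
$$\mathbb E\|AGA\|_2^2\le\nu\operatorname{rank}A\quad\text{for every projection }A.$$
*From $CLm$ independent copies of $G$ one can compute mutually orthogonal projections $A,B_1,\dots,B_J$ with sum $I$, where $J\le CL$ and $\operatorname{rank}A\le k$. The numbers $\tau_j=\lambda_1(B_jYB_j)_+$ satisfy*
$$\mathbb E\tau_j\le\lambda_{\lfloor k/4\rfloor+1}(Y)_++CL\sqrt{\nu/m}.$$

*Proof.* Start with $A=I$ and put $\lambda=(m\nu)^{-1/2}$. While $a=\operatorname{rank}A$ exceeds $k$, use $m$ fresh copies to form, on the range of $A$,
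$$U=\frac1m\sum_i\big(AG_iA+\lambda(AG_iA)^2\big).$$
The top $\lfloor a/2\rfloor$ eigenvectors of $U$ span the range of the next $A$. The other eigenvectors span the range of the next $B_j$.

Conditionally on the past,
$$\mathbb E\|U-AYA\|_1\le\sqrt a\sqrt{\nu a/m}+\lambda\nu a=2a\sqrt{\nu/m}.$$
By Weyl's inequalities and interlacing, the largest discarded eigenvalue satisfies
$$\lambda_{\lfloor a/2\rfloor+1}(U)\le\lambda_{\lfloor k/4\rfloor+1}(Y)+4\|U-AYA\|_1/a .$$
Lemma 3 gives $AYA\preceq U+\xi\sqrt{\nu/m}\,A$ with $\mathbb E\xi\le L$. Compress this inequality by $B_j$. ∎

## 4. Proof of Theorem 1

### The upper bound $(dr)^{3/2}\varepsilon^{-2}$

Let $\Xi=\bar F-\rho$. Lemma 2 gives $\mathbb E\|\Xi\|_1\le\sqrt d\,\mathbb E\|\Xi\|_2\le C\sqrt{d^3/n}$, which settles the case $r=d$.

In general, let $\hat\rho$ be the truncation of $\bar F$ to its $r$ largest singular values. Let $\|\cdot\|_{(2r)}$ denote the sum of the $2r$ largest singular values. Truncation is a best rank-$r$ approximation in every unitarily invariant norm, so
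$$\|\hat\rho-\rho\|_1=\|\hat\rho-\rho\|_{(2r)}\le2\|\Xi\|_{(2r)}.$$

Let $A$ project onto the top $r$ eigenvectors of $V=\mathbb EF^2$, and let $B=P_d-A$. By Lemma 2, $\operatorname{tr}AV\le CLd^{3/2}r^{1/2}$. It follows that $\|\mathbb E(BFB)^2\|\le\|BVB\|\le CLd^{3/2}r^{-1/2}$. Now
$$\|\Xi\|_{(2r)}\le2\sqrt r\,\|A\Xi\|_2+2r\|B\Xi B\|.$$
Using (T1) for the second term, we get
$$\mathbb E\|\hat\rho-\rho\|_1\le CL\big((dr)^{3/4}n^{-1/2}+dr/n\big).$$
So $CL^2(dr)^{3/2}\varepsilon^{-2}$ samples suffice.

### The upper bound $dr^2\varepsilon^{-4}$

Apply Lemma 4 with $G=F$, $\nu=CLd$, $k=4r$ and $m=\lceil C'L^5dr^2\varepsilon^{-4}\rceil$, where $C'$ is large. We have $\lambda_{r+1}(\rho)=0$, and each $B_j\rho B_j$ has rank at most $r$. Hence
$$\mathbb E\operatorname{tr}\rho(I-A)\le r\sum_j\mathbb E\tau_j\le CL^{5/2}r\sqrt{d/m}\le\varepsilon^2/16 .$$
Since $\|\rho-A\rho A\|_1\le2\sqrt{\operatorname{tr}\rho(I-A)}$, compressing by $A$ costs at most $\varepsilon/2$ in expectation.

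Output $A\bar FA$, computed from $m$ fresh samples. By Lemma 2,
$$\mathbb E\|A(\bar F-\rho)A\|_1\le Cr\sqrt{Ld/m}\le\varepsilon/2.$$

### The lower bound

We tilt the lowest Fock levels in random directions. The first-order effect is visible only for small $|x|$. An incoherent background masks the second-order effect.

Put $s=\min(\lfloor r/2\rfloor,\lfloor d/4\rfloor)$, $D=d-s$ and $\delta=24\varepsilon\le\frac12$. Let $U,W$ be independent Haar isometries from the range of $P_s$ into the range of $P_d-P_s$. Define
$$V=\sqrt{1-\delta^2}\,P_s+\delta U,\qquad\rho=\frac{VV^*+WW^*}{2s}\in\mathcal S(d,r).$$
We reveal $W$ to the estimator.

*Information required.* We have $(P_d-P_s)\rho P_s=\delta\sqrt{1-\delta^2}\,U/(2s)$. An estimator of risk $\varepsilon$ therefore gives $\hat U$ with $\mathbb E\|\hat U-U\|_1\le s/8$. Thus $\|\hat U-U\|_1\le s/4$ with probability at least $\frac12$.

If a trace-norm ball of radius $s/4$ contains an isometry $U_0$, then $\operatorname{Re}\operatorname{tr}U_0^*U\ge s/2$ on that ball. This function of $U$ is centered and $\sqrt s$-Lipschitz in Hilbert–Schmidt norm. On the unitary group in dimension $D$, an $\ell$-Lipschitz function exceeds its mean by $t$ with probability at most $\exp(-(D-2)t^2/(24\ell^2))$ [15, Theorem 5.17]. So the ball has prior mass at most $e^{-csd}$. By (T3),
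$$I(U;\text{data}\mid W)\ge csd.\tag{4}$$

*Information supplied.* Define the probability densities
$$f=\frac1s\sum_{k<s}h_k^2,\qquad q=\frac1D\sum_{s\le k<d}h_k^2 .$$
By (3), $q\le Cd^{-1/2}$.

Fix $(x,\theta)$, and split the vector $(h_k(x)e^{ik\theta})_{k<d}$ as $v_0+v_1$ according to whether $k<s$. Then
$$2s\,p_\rho=\|\sqrt{1-\delta^2}\,v_0+\delta U^*v_1\|^2+\|W^*v_1\|^2 .$$
Each of $U^*v_1$ and $W^*v_1$ is distributed as $\sqrt{Dq}$ times the first $s$ coordinates of a uniform unit vector in $\mathbb C^D$. In particular, $\mathbb E|\langle v_0,U^*v_1\rangle|^2=sfq$.

Write $\|W^*v_1\|^2=sq\,b$. Then $sb/D$ has the $\mathrm{Beta}(s,D-s)$ law. Hence $\mathbb Eb=1$ and $\operatorname{Var}b\le1/s$. For $t\le1$, Markov's inequality gives
$$\mathbb P(b\le t)=\mathbb P\big(\mathrm{Bin}(D-1,ts/D)\ge s\big)\le t .$$
Consequently $\mathbb Eb^{-1/2}\le2$ and $\mathbb E(\delta^2+b)^{-1}\le C\log(1/\delta)$.

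Averaging over $U$ with $W$ fixed, we obtain
$$\bar p:=\mathbb E_Up_\rho=\tfrac12\big[(1-\delta^2)f+(\delta^2+b)q\big],\qquad\operatorname{Var}_Up_\rho\le\frac Cs\big(\delta^2fq+\delta^4q^2\big).$$
By (T3), each sample contributes at most $\mathbb E_W\int\operatorname{Var}_U(p_\rho)/\bar p\,dx$ to the information.

For the quartic term, $\mathbb E_W\int q^2/\bar p\le C\log(1/\delta)$. For the quadratic term put $y=\sqrt{2s}+\sqrt L$. Use $\bar p\ge cf$ on $|x|\le y$, and $\bar p\ge c\sqrt{fqb}$ elsewhere. By Cauchy–Schwarz and (2),
$$\mathbb E_W\int\frac{fq}{\bar p}\le\frac{Cy}{\sqrt d}+C\Big(\int_{|x|>y}f\Big)^{1/2}\le C\sqrt{sL/d}.$$

If $\delta\ge1/d$, then $\log(1/\delta)\le L$. Otherwise $\delta^4\log(1/\delta)\le\delta^2/d$. In both cases
$$I(U;\text{data}\mid W)\le CLn\max\Big\{\frac{\delta^2}{\sqrt{sd}},\frac{\delta^4}s\Big\}.$$
Since $s\ge cr$, comparison with (4) proves the theorem. ∎

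**Remark.** This lower bound holds for any phases fixed in advance. Theorem 1 also remains true for noisy data with $\gamma\le c/d$. Indeed, replacing $|t|$ by $|t|e^{\gamma t^2}$ in $F$ and $K$ leaves the proof of Lemma 2 intact, and noise cannot decrease the risk.

## 5. Proof of Theorem 2

In this section constants may depend on $\kappa$.

### Upper bound

Let $n_j=2^j\lceil E\rceil$, $\Pi_0=P_{n_0}$ and $\Pi_j=P_{n_j}-P_{n_{j-1}}$. Markov's inequality gives $\operatorname{tr}\rho\Pi_j\le C2^{-\kappa j}$. By Cauchy–Schwarz, $\|\Pi_i\rho\Pi_j\|_1\le C2^{-\kappa(i+j)/2}$.

Use the estimator
$$\hat\rho=\sum_{i+j\le J}\Pi_i\bar F\,\Pi_j .$$
For $i\le j$, the block $\Pi_iF\Pi_j$ does not depend on the cutoff $d\ge n_j$. So we may apply Lemma 2 with $d=n_j$. The block has rank at most $n_i$, and therefore
$$\mathbb E\|\Pi_i(\bar F-\rho)\Pi_j\|_1\le C(n_in_j)^{3/4}\sqrt{\log(2n_J)/n}.$$
Summing over the blocks gives, for $J\ge1$,
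$$\mathbb E\|\hat\rho-\rho\|_1\le CJ2^{-\kappa J/2}+CJE^{3/2}2^{3J/4}\sqrt{\log(2n_J)/n}.$$
Take the least $J$ for which the first term is at most $\varepsilon/2$. Then $2^J$ equals $\varepsilon^{-2/\kappa}$ up to logarithms, and the upper bound follows.

### Lower bound

We show that a faint component on $d$ levels needs about $d^3/\varepsilon^2$ samples even when its total weight is only about $\varepsilon$. The vacuum hides it.

**Proposition 5.** *Let $d$ be large, let $0<w\le\frac12$, and let $\rho_0=(1-w)h_0h_0^*+wP_d/d$. Over the states with the same diagonal as $\rho_0$,*
$$\mathcal R_n\ge cL^{-3}\min\{w,\;d^{3/2}n^{-1/2}\}.$$

*Proof.* **Step 1: perturbations hidden by the vacuum.** Define
$$\pi_{jk}(i)=\frac{\binom ji\binom ki}{\binom{j+k}j},\qquad\Delta_{jk}=\sum_i(-1)^i\sqrt{\pi_{jk}(i)}\;h_{j-i}h_{k-i}^* .$$
Vandermonde's identity gives $\|\Delta_{jk}\|_2=1$.

For $\zeta\in\mathbb C$, the coherent state $e^{-|\zeta|^2}\sum_{a,b}\zeta^a\bar\zeta^b(a!\,b!)^{-1/2}h_ah_b^*$ has homodyne density
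$$h_0\big(x-\sqrt2\operatorname{Re}(\zeta e^{-i\theta})\big)^2=h_0(x)\sum_l\frac{(\zeta e^{-i\theta}+\bar\zeta e^{i\theta})^l}{\sqrt{l!}}\,h_l(x).$$
This is the generating function of the Hermite polynomials. Comparing coefficients of $\zeta^j\bar\zeta^k$ gives the exact identity
$$p_{\Delta_{jk}}(x,\theta)=e^{-i(j-k)\theta}h_0(x)h_{j+k}(x).$$

For $d/2\le k<j<d$, let $B_{jk}=(\Delta_{jk}+\Delta_{kj})/\sqrt2$. These $M\asymp d^2$ matrices are Hermitian, have zero diagonal, and have unit Hilbert–Schmidt norm. For real coefficients and $\Delta=\sum c_{jk}B_{jk}$, the identity gives
$$\mathbb E_\theta\int p_\Delta^2/h_0^2\,dx=\sum c_{jk}^2.\tag{5}$$

**Step 2: a variance bound.** We claim that
$$\Big\|\sum B_{jk}^2\Big\|\le CdL.\tag{6}$$
The sum is dominated by $\sum_{d/2\le j,k<d}\Delta_{jk}\Delta_{jk}^*$. This matrix is diagonal, with $a$th entry $\sum_{j,k}\pi_{jk}(j-a)$.

Let $p=j/(j+k)\in[\frac13,\frac23]$, and let $b_l$ be the $\mathrm{Bin}(l,p)$ mass function. By Stirling's formula and Hoeffding's inequality,
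$$\pi_{jk}(j-a)=\frac{b_j(a)\,b_k(j-a)}{b_{j+k}(j)}\le Cb_j(a)\le C\min\{d^{-1/2},\,e^{-2(a-jp)^2/d}\}.$$
For fixed $k$, the mean $jp=j^2/(j+k)$ grows by at least $\frac12$ when $j$ grows by 1. So at most $C\sqrt{dL}$ values of $j$ satisfy $|a-jp|\le\sqrt{dL}$. The sum over $j$ is therefore at most $C\sqrt L$, which proves (6).

**Step 3: orthogonalization.** The Hilbert–Schmidt Gram matrix of the $B_{jk}$ has trace $M$. It is block diagonal according to $j-k$, with blocks of size at most $d$. Hence its eigenvalues $g_1\ge g_2\ge\cdots$ are at most $d$. Some index $m$ satisfies
$$mg_m\ge M/(1+\log M)\ge cd^2/L,$$
and then $m\ge cd/L$.

Let $H_1,\dots,H_M$ be the combinations of the $B_{jk}$ given by the corresponding real orthonormal eigenvectors. They are mutually orthogonal, $\|H_i\|_2^2=g_i$, and $\sum H_i^2=\sum B_{jk}^2$.

**Step 4: packing.** For $\omega\in\{\pm1\}^m$ let $\Delta_\omega=\sigma\sum_{i\le m}\omega_iH_i$. By (T1) and (6), at least half of the sign vectors satisfy $\|\Delta_\omega\|\le C\sigma L\sqrt d$.

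A Hamming ball of radius $m/4$ has at most $2^me^{-m/8}$ points. We can therefore choose at least $\frac12e^{m/8}$ of those sign vectors at pairwise distance at least $m/4$. Any two of them satisfy
$$\|\Delta_\omega-\Delta_{\omega'}\|_1\ge\frac{\|\Delta_\omega-\Delta_{\omega'}\|_2^2}{\|\Delta_\omega-\Delta_{\omega'}\|}\ge\frac{\sigma^2mg_m}{C\sigma L\sqrt d}\ge\frac{c\sigma d^{3/2}}{L^2}.$$

Take $\sigma=c'\min\{n^{-1/2},\,wL^{-1}d^{-3/2}\}$ with $c'$ small. Then $\|\Delta_\omega\|\le w/d$, so $\rho_0+\Delta_\omega$ is a state. Since $p_{\rho_0}\ge h_0^2/2$, (5) bounds the $\chi^2$-divergence of its homodyne law from that of $\rho_0$ by $2\sigma^2m$. The mutual information is thus at most $2c'^2m$, and (T3) finishes the proof. ∎

To deduce the lower bound of Theorem 2, put $\Lambda=\log(E/\varepsilon)$ and $w=C'\Lambda^3\varepsilon$, with $C'$ large.

Suppose first that $w$ is below a sufficiently small constant. Take $d=\lfloor Ew^{-1/\kappa}\rfloor$. The states in Proposition 5 have $\operatorname{tr}\rho N^\kappa\le wd^\kappa\le E^\kappa$. Also $L\le C\Lambda$, so $cL^{-3}w>\varepsilon$. A risk of at most $\varepsilon$ then forces $n\ge cL^{-6}d^3\varepsilon^{-2}$, as required.

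Otherwise $1/\varepsilon\le C\Lambda^3$. For $\varepsilon_0(\kappa)$ small this forces $E$ to be large, and the bound follows from Theorem 1 with $d=r=\lfloor E\rfloor$. ∎

## 6. Proof of Theorem 3

### Lower bound

This bound is essentially in [6]; we give a short direct proof. Let $d=\lceil2\sqrt n\rceil$ and
$$\psi_\omega=\sqrt{1-1/d}\;h_0+\frac1d\sum_{k=1}^d\omega_kh_k,\qquad\omega\in\{\pm1\}^d.$$
These states have mean photon number at most 1.

If two sign vectors differ in one place, the $n$-fold tensor powers have overlap $(1-2/d^2)^n\ge\frac12$. Under any measurement, their outcome laws are therefore at total variation distance at most $\sqrt3/2$. So each entry $\rho_{k0}$ has average estimation error at least $c/d$.

Finally, $\|\hat\rho-\rho\|_1\ge d^{-1/2}\sum_{k=1}^d|\hat\rho_{k0}-\rho_{k0}|$. The risk is thus at least $cd^{-1/2}$.

### Upper bound

Most samples come from the low-energy part of the state, and they act as noise for the faint high-energy part. To study a distant region of phase space, we first use only the phases at which its projection is far from the origin. These samples reduce the possibilities to a list of low-dimensional subspaces. We then use all phases to choose from the list.

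Let $\rho=\psi\psi^*\in\mathcal P(E)$, let $\varepsilon$ be small, and put $m=\lceil\varepsilon^{-4}\rceil$. Constants may now depend on $E$. The symbol $\lesssim$ also hides absolute powers of $\log(1/\varepsilon)$. *Negligible* means $O(\varepsilon^b)$ for every $b$. It suffices to achieve risk $\lesssim\varepsilon$ with $\lesssim m$ samples.

Write $e_\theta=(\cos\theta,\sin\theta)$. Let $D(z)$ be the displacement operator, so that $D(z)^*X_\theta D(z)=X_\theta+z\cdot e_\theta$ and $\varphi_z=D(z)h_0$. We use these standard facts.

- $D(z)=e^{i|z|X_\theta}$ for a suitable $\theta$, and $\frac1{2\pi}\int\varphi_z\varphi_z^*\,dz=I$.
- The photon number of $\varphi_z$ is Poisson with mean $|z|^2/2$.
- The Husimi density $\mu(z)=|\langle\varphi_z,\psi\rangle|^2/(2\pi)$ satisfies $\int|z|^2\mu\le2E+2$.

### Step 1: reduction to discs

Cover $\{|z|\le1/\varepsilon\}$ by $O(\log(1/\varepsilon))$ discs with centers $z_i$ and radii $R_i$. Take $z_0=0$ and $R_0=\varepsilon^{-2/3}$. For $i\ge1$ take $|z_i|=20R_i\in[\varepsilon^{-2/3},\varepsilon^{-1}]$.

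Partition $\{|z|\le1/\varepsilon\}$ into sets $\Omega_i$ contained in the respective discs. Define
$$Q_i=D(z_i)P_{\lfloor2R_i^2\rfloor}D(z_i)^*,\qquad T_i=\frac1{2\pi}\int_{\Omega_i}\varphi_z\varphi_z^*\,dz .$$
Then $\|T_i\|\le1$, and $T_i(I-Q_i)$ is negligible by the Poisson tail bound. Moreover,
$$\Big\|\psi-\sum_iT_i\psi\Big\|^2\le\int_{|z|>1/\varepsilon}\mu\le C\varepsilon^2 .$$

Let $J_0=\lceil2E\rceil$. It suffices to estimate each vector $Q_i\rho h_j$, for $j<J_0$, with expected error $\lesssim\varepsilon$. Indeed, applying $T_i$ and summing over $i$ then estimates $\rho P_{J_0}=\psi(P_{J_0}\psi)^*$ with expected error $\lesssim\varepsilon$. This operator has rank one and norm at least $2^{-1/2}$. So the top left singular vector $\hat\psi$ of its estimate satisfies $\mathbb E\|\hat\psi\hat\psi^*-\rho\|_1\lesssim\varepsilon$.

Fix $i$. Write $Q=Q_i$, $R=R_i$ and $k=\lceil1/(\varepsilon^2R)\rceil$.

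**Proposition 6.** *From $\lesssim m$ samples one can construct a family $\mathcal V$ of subspaces of the range of $Q$, each of dimension $\lesssim k$, such that $\log|\mathcal V|\lesssim k$ and*
$$\mathbb E\min_{V\in\mathcal V}\operatorname{dist}(Q\psi,V)^2\lesssim\varepsilon^2 .$$

### Step 2: Proposition 6 implies the theorem

By (1), the vector
$$f(x,\theta)=\tfrac12\int|t|e^{itx}Qe^{-itX_\theta}h_j\,dt$$
has mean $v_0=Q\rho h_j=\langle\psi,h_j\rangle Q\psi$. By (2), $\|Qe^{-itX_\theta}h_j\|\le e^{-(|t|-24R)_+^2/4}$. Hence $\|f\|\le CR^2$.

Let $u$ be a unit vector in the range of $Q$. By (3), Plancherel's theorem in $x$, the decay just noted, and (1),
$$\mathbb E|\langle u,f\rangle|^2\le C\,\mathbb E_\theta\int t^2|\langle u,e^{-itX_\theta}h_j\rangle|^2dt\le CR .$$

Let $\bar f$ be the average over $m$ fresh samples. Let $S$ be the supremum of $|\langle u,\bar f-v_0\rangle|$ over all unit vectors $u\in V+V'$ with $V,V'\in\mathcal V$. Take a $\frac12$-net in each of these unit spheres. The logarithm of the total number of net points is $\lesssim k$. Bernstein's inequality gives
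$$\mathbb ES\lesssim\sqrt{kR/m}+kR^2/m\lesssim\varepsilon .$$

Let $\hat v$ and $v_*$ be points of $\bigcup\mathcal V$ nearest to $\bar f$ and to $v_0$, respectively. Expanding $\|\bar f-\hat v\|^2\le\|\bar f-v_*\|^2$ gives
$$\|\hat v-v_0\|^2-\|v_*-v_0\|^2\le2S\|\hat v-v_*\|.$$
Therefore $\|\hat v-v_0\|\le\|v_*-v_0\|+2S$, which has expectation $\lesssim\varepsilon$.

### Step 3: proof of Proposition 6

For $i=0$ we have $\operatorname{rank}Q\le2k$, so the single subspace $\operatorname{ran}Q$ will do.

For $i\ge1$, replace $\psi$ by $D(z_i)^*\psi$ and each observation $x$ by $x-z_i\cdot e_\theta$. Let $\rho$ and $\mu$ now refer to the displaced state. Then $Q$ becomes $P=P_d$, with $\sqrt{2d}\le2R$.

Choose a smooth function $0\le\zeta(\theta)\le1$ supported where $|z_i\cdot e_\theta|\ge10R$. We take it to be a rotation of one fixed nonzero function. The energy constraint and Markov's inequality give
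$$\int_{|x|\le5R}p_\psi(x,\theta)\,dx\le CR^{-2}\quad(\theta\in\operatorname{supp}\zeta),\qquad\int_{|z|\le5R}\mu\le CR^{-2}.\tag{7}$$

**The statistic.** Fix a real even Schwartz function $g$ whose Fourier transform is supported in $[-1,1]$ and equals 1 near 0. Thus $\int g=1$, and all higher moments of $g$ vanish. Define Hermitian matrices on the range of $P$ by
$$\langle u,G^0(x,\theta)u\rangle=\zeta(\theta)\,(p_u-g*p_u)(x,\theta),\qquad G=\mathbf 1_{|x|\le5R}\,G^0 .$$

The quadratic form $u\mapsto p_u(x,\theta)$ has rank one. Its compression by a projection $A\le P$ has Hilbert–Schmidt norm $p_A(x,\theta)$. So $\|AG^0A\|_2\le C\zeta\,m_A$. By (3), (7) and Lemma 1,
$$\|G\|\le CR,\qquad\mathbb E\|AGA\|_2^2\le CLR^{-2}\operatorname{rank}A.\tag{8}$$

For a unit vector $u$ in the range of $P$, the density $p_u$ is uniformly negligible on $|x|\ge4R$. This follows from (2) and the inequality $|u(x)|^2\le2\|\mathbf 1_{|\cdot|\ge|x|}u\|\|u'\|$. Since $g$ is Schwartz and $R\ge c\varepsilon^{-2/3}$, the means $Y=\mathbb EG$ and $Y^0=\mathbb EG^0$ differ negligibly.

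**Claim.** *There is a positive measure $\sigma$ on $\{|z|\le4R\}$, of mass at most $CR^{-2}$, such that $Z=\int P\varphi_z\varphi_z^*P\,d\sigma(z)$ satisfies*
$$P\rho P\preceq CR\,(Y+Z)+\varepsilon^2P.\tag{9}$$
*Moreover, $\|Y\|_1\le CR^{-2}$.*

*Proof of the claim.* Put $\Phi_u(w)=|\langle u,D(w)\psi\rangle|^2/(2\pi)$. Plancherel's theorem gives
$$\int p_\psi(x,\theta)\,p_u(x+y,\theta)\,dx=\int\Phi_u(ye_\theta+te_\theta^\perp)\,dt .$$
Therefore $\langle u,Y^0u\rangle=\int(K_0-K_1)\Phi_u\,dw$. Here $K_1(w)=\mathbb E_\theta\,\zeta(\theta)g(w\cdot e_\theta)$, and $K_0\ge0$ is defined by
$$\int K_0\Phi\,dw=\mathbb E_\theta\,\zeta(\theta)\int\Phi(te_\theta^\perp)\,dt .$$

Let $q_w$ be the density of $w\cdot e_\theta/|w|$ under the measure $\zeta(\theta)d\theta/(2\pi)$. It is smooth near 0, uniformly in $w$. We have
$$K_0(w)=q_w(0)/|w|,\qquad K_1(w)=\int q_w(s)\,g(|w|s)\,ds.$$
Taylor expansion of $q_w$ and the vanishing moments of $g$ give $|K_0-K_1|\le C|w|^{-8}$ for $|w|\ge1$. Also, $K_1$ is bounded.

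Put $\varpi(w)=(1+|w|)^{-8}$. Separating the term $K_0\mathbf 1_{|w|\le1}$, we get $Y^0=Y_1+Y_2$, where
$$\langle u,Y_1u\rangle=\frac1{2\pi}\mathbb E_\theta\,\zeta(\theta)\int_{-1}^1|\langle u,e^{itX_\theta}\psi\rangle|^2dt,\qquad\pm Y_2\preceq C\int\varpi(w)\,PD(w)\rho D(w)^*P\,dw .$$

We first bound $Y_2$. Let $\phi$ be the standard Gaussian density on $\mathbb R^2$. Then $\varpi\le C\,\varpi*\phi$. Also
$$\int\phi(w)D(w)\rho D(w)^*dw=\int\mu(z)\varphi_z\varphi_z^*\,dz,$$
since both sides have characteristic function $\chi_\rho e^{-t^2/2}$. It follows that
$$\pm Y_2\preceq C\int(\varpi*\mu)(z)\,P\varphi_z\varphi_z^*P\,dz .$$
The part with $|z|>4R$ is negligible by the Poisson tail bound. Let $\sigma$ be the restriction of $C(\varpi*\mu)\,dz$ to $|z|\le4R$. By (7), its mass is at most $CR^{-2}$. Up to a negligible error $\pm Y_2\preceq Z$, and so $\|Y_2\|_1\le CR^{-2}$.

Next, $Y_1$ is positive. By (2) and (7), $\|Pe^{itX_\theta}\psi\|^2\le CR^{-2}$ for $\theta\in\operatorname{supp}\zeta$. Hence $\operatorname{tr}Y_1\le CR^{-2}$, which proves the bound on $\|Y\|_1$.

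Finally, let $b=g*\mathbf 1_{[-4R,4R]}$. This function is bounded, has $\int b^2\le CR$, and has Fourier support in $[-1,1]$. Fourier inversion and Cauchy–Schwarz give
$$|\langle u,b(X_\theta)\psi\rangle|^2\le CR\int_{-1}^1|\langle u,e^{itX_\theta}\psi\rangle|^2dt .$$
The function $1-b$ is negligible on $[-3R,3R]$, so $(1-b(X_\theta))P$ is negligible by (2). Averaging against $\zeta$ gives $P\rho P\preceq CR\,Y_1$ up to a negligible error. Since $Y_1=Y^0-Y_2$, this proves (9). ∎

**The list.** Apply Lemma 4 to $G$ with $\nu=CLR^{-2}$. Its hypotheses hold by (8) and $m\ge R^4$. We obtain $A,B_1,\dots,B_J$ with $\operatorname{rank}A\le k$ and
$$\mathbb E\tau_j\lesssim\|Y\|_1/k+\sqrt{\nu/m}\lesssim\varepsilon^2/R.\tag{10}$$

For every $k$-tuple $w_1,\dots,w_k$ of points of $\varepsilon^{10}\mathbb Z^2\cap\{|z|\le5R\}$, put into $\mathcal V$ the subspace
$$\operatorname{ran}A+\operatorname{span}\{B_j\varphi_{w_l}:j\le J,\ l\le k\}.$$
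This family has the required dimensions and cardinality.

To find a good tuple we use Maurey's sampling argument. Draw $w_1,\dots,w_k$ independently from the normalization of $\sigma$, and round them to the grid. Rounding changes $Z$ by $O(\varepsilon^{10})$. Apply Lemma 3, with $\lambda=\frac12$, to the matrices $P\varphi_{w_l}\varphi_{w_l}^*P$, and fix an outcome with $\xi\le L$. Every $u$ in the range of $P$ that is orthogonal to all the $\varphi_{w_l}$ then satisfies
$$\langle u,Zu\rangle\lesssim\big(R^{-2}/k+\varepsilon^{10}\big)\|u\|^2\lesssim(\varepsilon^2/R)\|u\|^2.\tag{11}$$

Let $u_j$ be the component of $B_j\psi$ orthogonal to $\operatorname{span}_l\{B_j\varphi_{w_l}\}$. It lies in the range of $B_j$ and is orthogonal to every $\varphi_{w_l}$. It also satisfies $\langle u_j,\psi\rangle=\|u_j\|^2$. Testing (9) on $u_j$ and using (11), we get
$$\|u_j\|^4\lesssim(R\tau_j+\varepsilon^2)\|u_j\|^2 .$$
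By (10), $\mathbb E\sum_j\|u_j\|^2\lesssim\varepsilon^2$. This sum is the squared distance from $P\psi$ to the chosen member of $\mathcal V$. This proves Proposition 6 and Theorem 3. ∎

## 7. Proof of Theorem 4

Fix $\delta\in(0,\frac1{10})$. Constants may depend on $\alpha,\beta,\gamma,M$ and $\delta$. In each bound we let $n\to\infty$ and then $\delta\to0$.

### Upper bound

Expand $\psi=\frac1{2\pi}\int\langle\varphi_z,\psi\rangle\varphi_z\,dz$. We have $|\langle\varphi_{z'},D(w)\varphi_z\rangle|=e^{-|z'-z-w|^2/4}$ and $|w|^\alpha\le|z|^\alpha+|z'|^\alpha+|z'-z-w|^\alpha$. Hence
$$|\chi_\rho(t,\theta)|\le Ce^{-\beta|t|^\alpha}.$$

Define $u$ by $2\gamma u^2=(1-\delta)\log n$, and put $d=\lceil2u^2\rceil$. The same expansion and the Poisson tail bound give $\|(I-P_d)\psi\|\le Ce^{-\beta u^\alpha}$.

Average the matrix
$$\tfrac12\int_{|t|\le u}|t|\,e^{\gamma t^2+ity}P_de^{-itX_\theta}P_d\,dt$$
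over the noisy samples $(y,\theta)$. By (1), the expected operator-norm distance of this average from $\rho$ is at most
$$Cu^2e^{-\beta u^\alpha}+Cu^3e^{\gamma u^2}n^{-1/2}.$$
The second term is polynomially small in $n$. The projection onto the top eigenvector has trace-norm error of the same order. This proves the upper bound.

### Lower bound

Fix $\alpha'\in(\alpha,1)$. Fix a Gevrey bump $f\ge0$ of unit norm, supported in $[-1,1]$, with $|\hat f(t)|\le Ce^{-c|t|^{\alpha'}}$. The integral defining $\mathcal C$ is finite for $f$; call its value $M_0-1$.

Define $u$ by $2\gamma(1-2\delta)^2u^2=\log n$. Let $g$ be the positive unit vector proportional to $e^{-K(x-u)^2}$, where $K=5\gamma/\delta^2$. The integral defining $\mathcal C$ is at most $Ce^{\beta u^\alpha}$ for $g$. So, with $a=ce^{-\beta u^\alpha}$ and $c$ small, both unit vectors
$$\psi_\pm=(f\pm iag)/\sqrt{1+a^2}$$
define states $\rho_\pm\in\mathcal C(\beta,\alpha,M_0)$. Their difference is $\Delta=2ia(gf^*-fg^*)/(1+a^2)$, and $\|\Delta\|_1\ge a$ for large $u$.

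Let $q_\pm(y,\theta)$ be the noisy densities. By Le Cam's two-point bound, it suffices to show that their squared Hellinger distance is $o(1/n)$, uniformly in $\theta$.

The operator $e^{itX_\theta}$ is a translation of length $|t\sin\theta|$ followed by multiplication by a unimodular function. Hence $|\chi_\Delta|\le Ce^{-K(u-1-|t\sin\theta|)_+^2}$. Fourier inversion gives
$$\sup_y|q_+-q_-|\le Ce^{-4\gamma u^2}+C\exp\big(-\gamma(1-\delta)^2u^2/\sin^2\theta\big).\tag{12}$$

We also have $|p_\Delta|\le4\sqrt{p_fp_g}$. Here $p_g$ is a Gaussian density with bounded variance and mean at most $u$ in absolute value. So, for a large constant $C_1$,
$$\int_{|y|>C_1u}|q_+-q_-|\,dy\le Ce^{-2\gamma u^2}.\tag{13}$$

If $|\sin\theta|\le\frac12$, then (12) and (13) give $\int|q_+-q_-|\le Ce^{-2\gamma u^2}=o(1/n)$, which is enough.

Now let $|\sin\theta|>\frac12$. We need a lower bound on the densities. Mehler's formula gives $p_f=|\Psi|^2/(2\pi|\sin\theta|)$, where
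$$\Psi(z)=\int f(s)\exp\big(\tfrac i2s^2\cot\theta-izs/\sin\theta\big)\,ds .$$
The function $e^{2iz}\Psi(z)$ is analytic and bounded in the upper half-plane. Also $\operatorname{Re}\Psi(i)\ge c$, because $f\ge0$ and $|s^2\cot\theta|/2<1$ on its support. Poisson's inequality for the logarithm of the modulus therefore gives
$$\int\frac{\log^-|\Psi(x)|}{1+x^2}\,dx\le C.$$

Let $|y|\le C_1u$. By Jensen's inequality, the mean of $p_f$ over $[y,y+u^{2/3}]$ is at least $e^{-Cu^{4/3}}$. Since $\rho_++\rho_-\succeq ff^*$, convolution with the noise gives $(q_++q_-)(y,\theta)\ge e^{-Cu^{4/3}}$.

Bound $(\sqrt{q_+}-\sqrt{q_-})^2$ by $(q_+-q_-)^2/(q_++q_-)$ on $|y|\le C_1u$, and by $|q_+-q_-|$ elsewhere. By (12) and (13), its integral is at most
$$\exp\big(-2\gamma(1-\delta)^2u^2+Cu^{4/3}\big)=o(1/n).$$
Thus $\mathcal R_n\ge ca$, and the theorem follows. ∎
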